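\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\raw}{\rightarrow}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\fr}{Fra\"{i}ss\'{e}}

\title{Ramsey Transfer to Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the class of all finite groups, equipped with arbitrary linear orders in which the identity comes first, has the Ramsey property. In particular, the finite groups have a precompact Ramsey expansion. The proof transfers a Ramsey witness from a partial multiplication table to a possibly infinite group, and from there to a finite group. As applications, we compute the Ramsey degree of every finite group, and we identify the universal minimal flow of the automorphism group of Hall's universal locally finite group.
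\end{abstract}

\maketitle

\section{introduction}

A class $\K$ of finite structures has the \emph{Ramsey property (RP)} if for all $A, B \in \K$ and $r \geq 1$ there is $C \in \K$ such that, however the copies of $A$ in $C$ are colored with $r$ colors, some copy of $B$ has all of its copies of $A$ in one color. We then write $C \raw (B)^A_r$. Most natural classes acquire RP only after their members are expanded by further relations, such as a linear order. The expansion is \emph{precompact} if each member of the class is expanded in only finitely many ways. Such expansions compute universal minimal flows \cite{kpt05,nvt13}, and they supply the index structures for which generalized indiscernible sequences have the modeling property \cite{sc21}.

The finite groups form a \fr\ class, whose limit is Hall's universal locally finite group $\U$ \cite{ha59}. This paper concerns the following problem (see the discussions of open problems in \cite{hkn22,hk25}).

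\begin{quest}\label{qu}
Does the class of all finite groups have a precompact expansion with RP?
\end{quest}

For elementary abelian groups, the corresponding question is settled by the Graham--Leeb--Rothschild theorem \cite{glr72}, and partition properties of finite abelian groups are studied in \cite{vo80}. Beyond the abelian case, the recent evidence has been negative. Brenner, Hubi\v{c}ka, Jahel and Ne\v{s}et\v{r}il \cite{bhjn26} show that symplectic spaces over $\mathbb{F}_2$ have no precompact Ramsey expansion. They report a similar obstruction for Baudisch's class of groups of nilpotency class two and odd prime exponent.

The general theorems of the subject do not answer Question \ref{qu} either. Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{hn19} prove RP for ordered structures with functions. When $A$ and $B$ are groups, their theorem gives a witness $C$ with a binary operation, but there is no reason for the copies of $B$ in $C$ to fit together inside a group, let alone a finite one. What is missing is a mechanism for transferring RP, of the kind sought by Scow in \cite{sc21}.

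In this paper, we answer Question \ref{qu} positively. By an \emph{ordered group} we mean a group with a linear order on its underlying set in which the identity is least. No compatibility with the multiplication is assumed. Our main result, Theorem \ref{main}, is that
\begin{center}
\emph{the class of all finite ordered groups has RP.}
\end{center}
The witness may always be taken to be a symmetric group with its lexicographic order. In Theorem \ref{degrees}, we deduce a formula for the Ramsey degree of every finite group and a description of the universal minimal flow of $\Aut(\U)$, which is metrizable.

Section 2 fixes notation and states the results that we quote. In Section 3, we prove a combinatorial tool that replaces a graph by one without induced cycles of length four or five, while retaining control of colorings of cliques. It is in the spirit of the girth Ramsey theorem of Reiher and R\"{o}dl \cite{rr23}, which concerns edge colorings of linear hypergraphs. In Section 4, we represent group elements by cliques and use a small cancellation argument to obtain a Ramsey witness inside a possibly infinite group (Theorem \ref{seed}). In Section 5, we show that any such witness transfers to a finite group (Theorem \ref{finite}). There we combine the partite construction of Ne\v{s}et\v{r}il and R\"{o}dl \cite{nr89} with the Ribes--Zalesskii theorem, whose connection with finite structures goes back to Herwig and Lascar \cite{hl00}. Section 6 contains the applications.

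\section{preliminaries}

\subsection{Notation and conventions}

\subsubsection{Graphs}
Graphs are finite and simple. A \emph{clique} is a possibly empty set of pairwise adjacent vertices. A graph homomorphism is injective on each clique. A \emph{short hole} is an induced cycle of length $4$ or $5$.

\subsubsection{Groups}
Cosets are left cosets. An embedding of ordered groups is an injective homomorphism that preserves the order. A finite ordered group $C$ embeds in $\Sym(|C|)$ with the lexicographic order: let $C$ act on itself by left multiplication, and compare permutations at the least point $1$.

\subsubsection{Ramsey notions}
An \emph{$r$-coloring} of a set is a function from it to a fixed set of size $r$.

\begin{dfn}
Let $A, B$ be finite ordered groups, and let $T$ be a linearly ordered set with a partial binary operation. A \emph{copy} of $B$ in $T$ is a subset on which the operation is total, which is closed under the operation, and which is isomorphic to $B$ as an ordered group. A finite family $\B$ of copies of $B$ is \textbf{$r$-Ramsey for $A$} if, for every $r$-coloring of the copies of $A$ in $T$, some member of $\B$ has all of its copies of $A$ in one color.
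\end{dfn}

A class of rigid structures with RP and the joint embedding property has the amalgamation property \cite{ne05}. Applying RP repeatedly, one can homogenize colorings of copies of finitely many structures at once.

\subsection{Results that we quote}

A \emph{line} of length $N$ over a set $\Sigma$ is a word $\ell \in (\Sigma \cup \{*\})^N$ in which $*$ occurs. Its \emph{points} are the words obtained by substituting one element of $\Sigma$ for all occurrences of $*$.

\begin{thm}[\cite{hj63}]\label{hj}
For every finite nonempty $\Sigma$ and every $r$ there is $N$ such that every $r$-coloring of $\Sigma^N$ is constant on the points of some line.
\end{thm}

\begin{thm}[{\cite{hn19}; see also \cite[Theorem 1.3]{ehn21}}]\label{hn}
The class of finite linearly ordered sets with a partial binary operation has RP, where substructures are required to be closed under the operation.
\end{thm}

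\begin{thm}[\cite{rz93}]\label{rz}
In a finitely generated virtually free group, a product of finitely many cosets of finitely generated subgroups is closed in the profinite topology. That is, if the product omits $1$, then so does its image in some finite quotient.
\end{thm}

The theorem in \cite{rz93} is stated for products of finitely generated subgroups of a free group. To obtain the form above, take a free normal subgroup $F$ of finite index. Each finitely generated subgroup $K$ is a finite union of cosets of $K \cap F$. So the given product is a finite union of translates of products of finitely generated subgroups of $F$.

\begin{prop}[see \cite{se80}]\label{amalgam}
Let $Q$ be the free product of a finite group $C$ and finitely many finite groups $P_\ell$, with each $P_\ell$ amalgamated to $C$ along a common subgroup $C_\ell$.
\begin{enumerate}
\item $Q$ is virtually free, it contains $C$ and the $P_\ell$, and $C \cap P_\ell = C_\ell$.
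\item Form the bipartite graph with the cosets of $C$ on one side and the cosets of the $P_\ell$, indexed by $\ell$, on the other, joining two cosets if they meet. This graph is a tree.
\item Suppose that $K \leq C$ and $K_\ell \leq P_\ell$ satisfy $K \cap C_\ell = K_\ell \cap C_\ell$ for all $\ell$. Then the subgroup generated by $K$ and all the $K_\ell$ meets $P_\ell$ in $K_\ell$.
\end{enumerate}
\end{prop}

The tree in (2) is the Bass--Serre tree. For (3), attach the $P_\ell$ one at a time. By the normal form theorem, if subgroups of the two factors of an amalgam meet the amalgamated subgroup in the same set, then the group they generate meets each factor in the given subgroup.

\section{transfer to graphs without short holes}

The following notion is a relative of the color-homogenizing maps of \cite{sc21}.

\begin{dfn}\label{desc}
A graph homomorphism $f: Z \raw X$ is \textbf{$r$-descending} if for every $r$-coloring $\chi$ of the cliques of $Z$ there is an $r$-coloring $\bar\chi$ of the cliques of $X$ with the following property. For every clique $\tau$ of $X$ there is a homomorphism $h: \tau \raw Z$ such that $f \circ h$ is the identity and
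$$\chi(h(\sigma)) = \bar\chi(\sigma) \quad \textrm{for all } \sigma \subseteq \tau .$$
\end{dfn}

\begin{obs}\label{comp}
A composition of $r$-descending maps is $r$-descending.
\end{obs}

We build descending maps from cosets in auxiliary finite groups. Let $S$ be a finite set, $F$ the free group on $S$, and $\Gamma$ a quotient of $F$. For $J \subseteq S$, let $F_J \leq F$ and $\Gamma_J \leq \Gamma$ be the subgroups generated by $J$. A \emph{standard coset} is a coset of some $\Gamma_J$. Let $\rho_J$ be the endomorphism of $F$ that fixes $J$ and sends $S \setminus J$ to $1$. Call $\Gamma$ \emph{retractive} if every $\rho_J$ induces an endomorphism of $\Gamma$.

\begin{obs}\label{helly}
Let $\Gamma$ be retractive. Applying $\rho_I$ shows that $\Gamma_I \cap \Gamma_J = \Gamma_{I \cap J}$. Also, three standard cosets that meet pairwise have a common point. To see this, translate them so that they are $\Gamma_I$, $\Gamma_J$ and $C$, and take $a \in \Gamma_I \cap C$ and $b \in \Gamma_J \cap C$. Then $\rho_I(b) = a\rho_I(a^{-1}b)$ lies in all three.
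\end{obs}

Groups like those in the next proposition were constructed by Januszkiewicz and \'{S}wi\k{a}tkowski \cite{js06} and by Otto \cite{ot12}. We include a proof, following Otto's method, because we need the listed properties together.

\begin{prop}\label{acyclic}
For every finite $S$ and every $M \geq 1$ there is a finite retractive quotient $\Gamma$ of $F$ such that:
\begin{enumerate}
\item each $s \in S$ has order at least $M$ in $\Gamma$;
\item in any cyclic sequence of $4$ or $5$ standard cosets in which consecutive terms meet, some two nonconsecutive terms meet.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma$ be any finite retractive quotient. A \emph{chain} over $\Gamma$ is a set $C = C_1 \cup \cdots \cup C_m$, where $1 \leq m \leq 4$, together with sets $J_i \subseteq S$, such that:
\begin{itemize}
\item $C_i$ is nonempty and carries a simply transitive right action of $\Gamma_{J_i}$;
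\item $C_i \cap C_{i+1}$ is one orbit of $\Gamma_{J_i \cap J_{i+1}}$ in both $C_i$ and $C_{i+1}$, and the two actions of this subgroup on it agree;
\item $C_i \cap C_k = \emptyset$ if $|i-k|>1$.
\end{itemize}
Its \emph{rank} is $\max_i |J_i|$. There are finitely many chains up to isomorphism. The group $F$ acts on $C$: a generator $s$ acts as given on each $C_i$ with $s \in J_i$, and fixes all remaining points.

Fix $I \subseteq S$, and call the $\Gamma_{I \cap J_i}$-orbits in $C_i$ the \emph{blocks} of $C_i$. By Observation \ref{helly}, a block of $C_i$ meets $C_{i+1}$ in at most one orbit of $\Gamma_{I \cap J_i \cap J_{i+1}}$. Thus it meets at most one block of $C_{i+1}$, and similarly at most one block of $C_{i-1}$. It follows that an $F_I$-orbit $O$ in $C$ consists of one block of $C_i$ for each $i$ in some interval. So $O$ is itself a chain, with index sets $I \cap J_i$. An element $w \in F$ acts on the chain $O$ as $\rho_I(w)$ acts on the subset $O$ of $C$.

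Let $\Gamma^0 = (\mathbb{Z}/M\mathbb{Z})^S$. Given a retractive $\Gamma^j$, let $\Gamma^{j+1}$ be the quotient of $F$ by those $w$ that are trivial in $\Gamma^j$ and act trivially on all chains over $\Gamma^j$ of rank at most $j$. By the previous paragraph, if $w$ has these properties then so does $\rho_I(w)$. Hence $\Gamma^{j+1}$ is finite and retractive.

We show by induction on $j$ that $\Gamma^{j+1}_I \raw \Gamma^j_I$ is injective whenever $|I| \leq j$. This is clear for $j=0$. Let $j \geq 1$, let $w \in F_I$ be trivial in $\Gamma^j$, and let $O$ be an $F_I$-orbit in a chain over $\Gamma^j$. If $I \subseteq J_i$ for one of the blocks of $O$, then that block is $F_I$-invariant. It is then all of $O$, and $w$ acts trivially on it. Otherwise the chain $O$ has rank at most $j-1$. By induction it is also a chain over $\Gamma^{j-1}$, so $w$ acts trivially on it by the definition of $\Gamma^j$. Thus $w$ is trivial in $\Gamma^{j+1}$.

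Put $\Gamma = \Gamma^{|S|} = \Gamma^{|S|+1}$. Then (1) holds, and the action of $F$ on every chain over $\Gamma$ factors through $\Gamma$. Suppose that $C_0, \ldots, C_m$, where $m \in \{3,4\}$, is a counterexample to (2), with $C_i$ a coset of $\Gamma_{J_i}$. Then $C_1 \cup \cdots \cup C_m$ is a chain. Take $a \in C_0 \cap C_1$ and $b \in C_0 \cap C_m$. Passing through $C_1, \ldots, C_m$ in turn gives a word that represents $a^{-1}b$ and carries $a$ to $b$ in the chain. Since $a^{-1}b \in \Gamma_{J_0}$, some element of $F_{J_0}$ also carries $a$ to $b$. But $C_0 \cap C_1$ is disjoint from $C_2, \ldots, C_m$, so it is $F_{J_0}$-invariant in the chain. Therefore $b \in C_1 \cap C_m$, a contradiction.
\end{proof}

The random choice in the next proof is modeled on the argument of \cite{nr78}.

\begin{prop}\label{step}
Let $X$ be a graph, $I$ an independent set of vertices, and $W$ a set of vertices that is disjoint from $I$ and contains no short hole. For every $r$ there is an $r$-descending map $f: Z \raw X$ such that $f^{-1}(W \cup I)$ contains no short hole.
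\end{prop}

\begin{proof}
For $v \in I$, let $Y_v$ be the set of neighbors of $v$, and let
$$S_v = \{(v,\alpha) \mid \alpha \subseteq Y_v \textrm{ is a clique}\}.$$
This set is nonempty, as $\alpha$ may be empty. Put $S = \bigcup_{v \in I} S_v$. For a vertex $x$ of $X$, put $S^x = \{(v,\alpha) \in S \mid x \in \alpha\}$. Choose $\varepsilon \in (0,1)$ and then $M$ so that
$$|I|(r^{|S|}+2)\varepsilon < 1 \quad \textrm{and} \quad 2^{|S|}e^{-\varepsilon^2 M} < 1/2 .$$
Take $\Gamma$ from Proposition \ref{acyclic}, and write $\Lambda_v = \Gamma_{S_v}$ and $\rho_v = \rho_{S_v}$.

A \emph{cylinder} in $\Lambda_v$ is a set $\bigcap_{s \in S_v} U_s$, where each $U_s \subseteq \Lambda_v$ is a union of cosets of $\gen{s}$. There are at most $2^{|S||\Lambda_v|/M}$ cylinders. Form $\Omega_v \subseteq \Lambda_v$ by including each element independently with probability $\varepsilon$. Since $|\Lambda_v| \geq M$, the probability that $\Omega_v$ misses some cylinder of size at least $\varepsilon|\Lambda_v|$ is at most
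$$\bigl(2^{|S|}e^{-\varepsilon^2 M}\bigr)^{|\Lambda_v|/M} < 1/2 .$$
By Markov's inequality, we may therefore fix $\Omega_v$ of size at most $2\varepsilon|\Lambda_v|$ that meets all such cylinders.

\smallskip
\emph{The graph $Z$.} For $\gamma \in \Gamma$ let $I(\gamma) = \{v \in I \mid \rho_v(\gamma) \in \Omega_v\}$, and define
$$X_\gamma = \begin{cases}
X \setminus I & \textrm{if } I(\gamma) = \emptyset,\\
Y_v \cup \{v\} & \textrm{if } I(\gamma) = \{v\},\\
\bigcap_{v \in I(\gamma)} Y_v & \textrm{if } |I(\gamma)| \geq 2.
\end{cases}$$
Whether $x \in X_\gamma$ depends only on $x$ and the coset $\gamma\Gamma_{S^x}$. Indeed, for $x \in I$ this coset is a singleton. For $x \notin I$, we have $x \in X_\gamma$ if and only if $I(\gamma)$ contains no $v$ with $x \notin Y_v$, and for such $v$ the map $\rho_v$ kills $\Gamma_{S^x}$.

The vertices of $Z$ are the pairs $(x, \gamma\Gamma_{S^x})$ with $x \in X_\gamma$. Join $(x,C)$ to $(y,C')$ if $x$ and $y$ are adjacent and $C \cap C' \neq \emptyset$. Let $f(x,C) = x$. The map $h_\gamma(x) = (x,\gamma\Gamma_{S^x})$ is an isomorphism from the induced subgraph $X_\gamma$ onto the subgraph of $Z$ induced on the vertices whose coset contains $\gamma$.

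\smallskip
\emph{Short holes.} Suppose that $f^{-1}(W \cup I)$ contains a short hole. By Proposition \ref{acyclic}(2), applied once or twice, we may triangulate it by diagonals joining vertices whose cosets meet. The three cosets of each triangle have a common point, by Observation \ref{helly}. If $(x,C)$ and $(y,C')$ are the ends of a diagonal, then they are distinct and nonadjacent in $Z$, so $x$ and $y$ are distinct and nonadjacent in $X$. Hence $S^x \cap S^y = \emptyset$, and $C \cap C'$ is a single point.

Consequently one point $\gamma$ lies in all the cosets, and the hole is the image under $h_\gamma$ of a short hole in $X_\gamma \cap (W \cup I)$. A vertex of $X_\gamma \cap I$ is adjacent to all other vertices of $X_\gamma$, so it is not on this hole. Thus the hole lies in $W$, a contradiction.

\smallskip
\emph{Colorings.} Let $\chi$ be an $r$-coloring of the cliques of $Z$, and fix $v \in I$. The condition $I(\gamma) \subseteq \{v\}$ depends only on $\gamma\Lambda_v$, and it implies $Y_v \subseteq X_\gamma$. Partition each coset of $\Lambda_v$ satisfying this condition into at most $r^{|S|}$ \emph{$v$-classes}, according to the value of
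$$\bigl(\chi(h_\gamma(\alpha)) \mid (v,\alpha) \in S_v\bigr).$$
The clique $h_\gamma(\alpha)$ does not change when $\gamma$ is multiplied on the right by the generator $(v,\alpha)$. Moreover, $\rho_v$ maps the coset bijectively onto $\Lambda_v$ and commutes with right multiplication by $\Lambda_v$. So $\rho_v$ maps each $v$-class onto a cylinder.

At most $r^{|S|}\varepsilon|\Gamma|$ elements lie in $v$-classes of size less than $\varepsilon|\Lambda_v|$, and at most $2\varepsilon|\Gamma|$ elements $\gamma$ have $v \in I(\gamma)$. By the choice of $\varepsilon$, there is $\gamma$ with $I(\gamma) = \emptyset$ whose $v$-class has size at least $\varepsilon|\Lambda_v|$ for every $v \in I$. By the choice of $\Omega_v$, this $v$-class contains some $\gamma_v$ with $I(\gamma_v) = \{v\}$.

A clique $\sigma$ of $X$ contains at most one vertex of $I$. Put $\bar\chi(\sigma) = \chi(h_\gamma(\sigma))$ if it contains none, and $\bar\chi(\sigma) = \chi(h_{\gamma_v}(\sigma))$ if it contains $v \in I$. Since $\gamma$ and $\gamma_v$ are in the same $v$-class, the restrictions of $h_\gamma$ and of the $h_{\gamma_v}$ are the maps required by Definition \ref{desc}.
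\end{proof}

\begin{cor}\label{holes}
For every graph $X$ and every $r$ there is an $r$-descending map $Z \raw X$ such that $Z$ has no short hole.
\end{cor}

\begin{proof}
List the vertices of $X$ as $x_1, \ldots, x_n$. Starting from the identity map of $X$, apply Proposition \ref{step} $n$ times. At step $i$, let $I$ be the preimage of $x_i$ and $W$ the preimage of $\{x_1, \ldots, x_{i-1}\}$ in the current graph. The composite map is $r$-descending by Observation \ref{comp}.
\end{proof}

\section{transfer to arbitrary groups}

Throughout this section, fix $r$ and finite ordered groups $A, B$ such that $A$ embeds in $B$. By Theorem \ref{hn}, there is a finite ordered set $T$ with a partial operation such that $T \raw (B)^A_r$. Copies of $B$ with different identity elements share no copy of $A$. So for some element of $T$, which we call $1$, the family $\B$ of copies of $B$ with identity $1$ is $r$-Ramsey for $A$. Otherwise, we could combine bad colorings for the different identity elements.

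Let $A_1, \ldots, A_m$ be the copies of $A$ contained in members of $\B$, and put $A_0 = \{1\}$. By a \emph{subgroup of $T$} we mean a subgroup of a member of $\B$. All of these inherit the same operation, so an intersection of subgroups of $T$ is a subgroup of $T$.

We cannot usefully apply Corollary \ref{holes} with the elements of $T$ as vertices, since cliques would not be closed under multiplication. Instead, we represent elements by cliques.

\begin{dfn}\label{marking}
A \textbf{marking} of a graph $X$ assigns to each clique $\sigma$ a subgroup $G(\sigma)$ of $T$, so that $G(\emptyset) = \{1\}$ and
$$G(\sigma \cap \tau) = G(\sigma) \cap G(\tau) \quad \textrm{whenever $\sigma \cup \tau$ is a clique.}$$
The marking is \textbf{Ramsey} if for every $r$-coloring of the cliques there are a color $c$ and a clique $\tau$ such that $G(\tau) \in \B$, and every copy of $A$ in $G(\tau)$ equals $G(\sigma)$ for some $\sigma \subseteq \tau$ of color $c$.
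\end{dfn}

\begin{prop}\label{marked}
Some graph without short holes has a Ramsey marking.
\end{prop}

\begin{proof}
For $0 \leq j \leq m$ we construct a graph $X_j$, partitioned into independent sets $V_0, \ldots, V_j$, and an assignment $G$ of subgroups of $T$ to its cliques. Call a clique \emph{full} if it meets every part. We require:
\begin{enumerate}[label=(\roman*)]
\item For all cliques $\sigma \subseteq \tau$,
$$G(\sigma) = G(\tau) \cap \bigcap \{A_i \mid 0 \leq i \leq j,\ \sigma \cap V_i = \emptyset\}.$$
\item For every $r$-coloring $\chi$ of the cliques there are colors $c_1, \ldots, c_j$ as follows. Every $B' \in \B$ equals $G(\tau)$ for a full clique $\tau$ such that $\chi(\tau \setminus V_i) = c_i$ whenever $1 \leq i \leq j$ and $A_i \subseteq B'$.
\end{enumerate}
Let $X_0$ be the edgeless graph on $\B$, with $G(\{B'\}) = B'$ and $G(\emptyset) = \{1\}$.

Given $X_j$, let $\Sigma$ be the set of full cliques $\tau$ with $A_{j+1} \subseteq G(\tau)$. It is nonempty by (ii). Take $N$ from Theorem \ref{hj} for $\Sigma$ and $r$. Let $Y$ be the graph with parts $V_0^N, \ldots, V_j^N$, in which two vertices are adjacent if they are adjacent in every coordinate. A line $\ell$ of length $N$ over $\Sigma$ defines an embedding of $X_j$ onto an induced subgraph of $Y$. Namely, for $v \in V_i$, the $k$th coordinate of $\ell(v)$ is $v$ if $\ell_k = *$, and otherwise it is the vertex of the clique $\ell_k$ in $V_i$.

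Obtain $X_{j+1}$ from $Y$ by adding a new part, whose vertices are the lines, and joining each line $\ell$ to all vertices of $\ell(X_j)$. A clique of $X_{j+1}$ is either a clique $\sigma$ of $Y$, with coordinate projections $\sigma_1, \ldots, \sigma_N$, or has the form $\ell(\tau) \cup \{\ell\}$ for a clique $\tau$ of $X_j$. Define
$$G'(\sigma) = A_{j+1} \cap G(\sigma_1) \cap \cdots \cap G(\sigma_N), \qquad G'(\ell(\tau) \cup \{\ell\}) = G(\tau).$$

Condition (i) is inherited from $X_j$ if both cliques lie in $Y$, or if both contain a line. For the remaining case it suffices to check that
$$G'(\ell(\sigma)) = A_{j+1} \cap G(\sigma)$$
for cliques $\sigma$ of $X_j$. The projection of $\ell(\sigma)$ to a coordinate with $\ell_k = *$ is $\sigma$. Any other projection $\sigma'$ is a subset of a member of $\Sigma$ and meets the same parts as $\sigma$. So (i) gives $G(\sigma') \supseteq A_{j+1} \cap G(\sigma)$, and the equality follows.

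For (ii), let $\chi$ color the cliques of $X_{j+1}$. Each word in $\Sigma^N$ determines a clique of $Y$. Hence there are a line $\ell$ and a color $c_{j+1}$ with $\chi(\ell(\tau)) = c_{j+1}$ for all $\tau \in \Sigma$. Apply (ii) for $X_j$ to the coloring $\sigma \mapsto \chi(\ell(\sigma) \cup \{\ell\})$. If $\tau$ is the resulting clique for $B'$, then $\ell(\tau) \cup \{\ell\}$ is as required. This completes the construction.

By (i), $G$ is a marking of $X_m$, and $G(\tau \setminus V_i) = A_i$ whenever $\tau$ is full and $A_i \subseteq G(\tau)$. Given $\chi$, take $c_1, \ldots, c_m$ from (ii) and give $A_i$ the color $c_i$. Some member of $\B$ is homogeneous for this coloring, so the marking is Ramsey.

Finally, take $f: Z \raw X_m$ from Corollary \ref{holes}. Since $f$ is injective on cliques, $\sigma \mapsto G(f(\sigma))$ is a marking of $Z$. It is Ramsey because $f$ is $r$-descending.
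\end{proof}

Fix a graph $Z$ and a marking $G$ as in Proposition \ref{marked}. Call two cliques \emph{compatible} if their union is a clique. The next statement is a known fact from the theory of systolic complexes, and we include the short proof.

\begin{prop}\label{chord}
In a cyclic sequence $\sigma_1, \ldots, \sigma_d$ of cliques of $Z$, where $d \in \{4,5\}$ and consecutive terms are compatible, some two nonconsecutive terms are compatible.
\end{prop}

\begin{proof}
Suppose that this fails with $d=4$. Choose distinct nonadjacent vertices $x_1 \in \sigma_1$, $x_3 \in \sigma_3$, and distinct nonadjacent vertices $x_2 \in \sigma_2$, $x_4 \in \sigma_4$. These form a short hole.

For $d=5$, take a counterexample with $\sum_i |\sigma_i|$ least. No $\sigma_i$ is empty. They are not all singletons, since they would then form a short hole. So we may assume that $\sigma_1$ is the union of two proper subsets $\sigma'$ and $\sigma''$. By minimality, $\sigma'$ is compatible with $\sigma_3$ or $\sigma_4$. In the first case it is also compatible with $\sigma_4$, by the case $d=4$ for $\sigma', \sigma_3, \sigma_4, \sigma_5$. Likewise $\sigma''$ is compatible with $\sigma_4$. Hence so is $\sigma_1$, a contradiction.
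\end{proof}

\begin{dfn}
Let $\E$ be the set of pairs $(t,\sigma)$ such that $\sigma$ is a clique of $Z$, minimal subject to $t \in G(\sigma)$. Two such pairs are \emph{compatible} if their cliques are. For a clique $\tau$, put $\E(\tau) = \{(t,\sigma) \in \E \mid \sigma \subseteq \tau\}$.
\end{dfn}

By Definition \ref{marking}, the map $(t,\sigma) \mapsto t$ is a bijection from $\E(\tau)$ to $G(\tau)$. We use it to make $\E(\tau)$ a group, with identity $1 = (1,\emptyset)$. If $\tau \subseteq \tau'$, then $\E(\tau)$ is a subgroup of $\E(\tau')$. Thus inverses, and products of compatible elements, are well defined in $\E$. Pairwise compatible elements lie in a common $\E(\tau)$.

Let $\Delta$ be the semigroup with generating set $\E$ and defining relations $e \cdot e' = ee'$ for all compatible $e, e'$. It is a group, because $1$ is compatible with every element and every generator has an inverse.

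The following is a small cancellation argument, of the type used for the developability theorem in \cite{js06} and for partial groups in \cite{gi14}.

\begin{prop}\label{embed}
The natural map $\E \raw \Delta$ is injective.
\end{prop}

\begin{proof}
Consider a simple plane graph in which every face, including the outer face, is a triangle. Label its directed edges by elements of $\E$, with opposite directions having inverse labels. Call a triangle \emph{exact} if the labels around it lie in a common $\E(\tau)$ and have product $1$. Call the labeled graph a \emph{diagram} if all inner faces are exact.

We claim that the outer triangle of a diagram is exact. Take a counterexample with the fewest vertices. It has at least four. Every triangle other than the outer one bounds an inner face. Otherwise it would enclose a smaller diagram and so be exact, and deleting its interior would give a smaller counterexample.

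By Euler's formula, $\sum_v (6 - \deg v) = 12$. The three outer vertices contribute at most $9$, so some inner vertex $v$ has degree $d \leq 5$. Let $w_1, \ldots, w_d$ be its neighbors in cyclic order, and let $e_i$ label the edge from $v$ to $w_i$. Nonconsecutive neighbors are nonadjacent, by the previous paragraph. Consecutive $e_i$ are compatible, and the edge from $w_i$ to $w_{i+1}$ has label $e_i^{-1}e_{i+1}$.

Delete $v$. By Proposition \ref{chord}, the polygon $w_1 \cdots w_d$ can be triangulated by diagonals $w_iw_k$ such that $e_i$ and $e_k$ are compatible. Give such a diagonal the label $e_i^{-1}e_k$. For each new face, the three elements $e_i$ involved lie in a common $\E(\tau)$, so the face is exact. This is a smaller counterexample, which proves the claim.

Now suppose that $e, e' \in \E$ are equal in $\Delta$. Then a sequence of nonempty words leads from $e$ to $e'$, each step replacing two adjacent compatible letters by their product, or the reverse. Append the letters $e'^{-1}$ and $1$ to each word. Write the resulting words, all of length at least $3$, on disjoint concentric cycles, with the first word outermost. Join corresponding vertices of consecutive cycles by edges labeled $1$. This cuts each annulus into quadrilaterals and one pentagon. The labels around each of these lie in one group $\E(\tau)$ and have product $1$. Triangulate each by diagonals running from one cycle to the other, labeled so that the new triangles are exact. The innermost triangle reads $e', e'^{-1}, 1$ and is exact, so we have a diagram. Its outer triangle reads $e, e'^{-1}, 1$. By the claim, $e = e'$.
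\end{proof}

\begin{thm}\label{seed}
Some ordered group, possibly infinite, contains a finite family of copies of $B$ that is $r$-Ramsey for $A$.
\end{thm}

\begin{proof}
Regard $\E$ as a subset of $\Delta$. Order $\Delta$ so that $1$ is least and $(t,\sigma) < (t',\sigma')$ whenever $t < t'$ in $T$. Then $\E(\tau) \raw G(\tau)$ is an isomorphism of ordered groups for every clique $\tau$.

Given an $r$-coloring of the copies of $A$ in $\Delta$, give a clique $\sigma$ the color of $\E(\sigma)$ if this is a copy of $A$, and any color otherwise. Take $c$ and $\tau$ as in Definition \ref{marking}. Then $\E(\tau)$ is a copy of $B$ whose copies of $A$ all have color $c$. So $\{\E(\tau) \mid G(\tau) \in \B\}$ is the desired family.
\end{proof}

\section{transfer to finite groups}

We do not know whether the group just constructed is residually finite. In this section we show that it does not matter.

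Let $\Delta$ now be any ordered group, and $\B$ any finite family of copies of $B$ in $\Delta$. Let $A_1, \ldots, A_m$ be the copies of $A$ contained in members of $\B$, and put $\Hh = \B \cup \{A_1, \ldots, A_m\}$. We run a partite construction over $\Delta$. The projection of a picture to $\Delta$ is only partially defined, and it is only required to respect short products.

\begin{dfn}\label{pic}
Let $n \geq 2$. An \textbf{$n$-picture} consists of a group $P$, finitely generated subgroups $D_H \leq P$ for $H \in \Hh$, a map $\pi: \bigcup_H D_H \raw \Delta$, and a finite set $\Ss$ of homomorphisms $s: B_s \raw P$ with $\{B_s \mid s \in \Ss\} = \B$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item $\pi$ restricts to a homomorphism $D_H \raw H$, for each $H \in \Hh$;
\item if $x_1, \ldots, x_n \in \bigcup_H D_H$ and $x_1 \cdots x_n = 1$, then $\pi(x_1) \cdots \pi(x_n) = 1$;
\item for all $s \in \Ss$ and $H \in \Hh$, we have $s(B_s \cap H) \subseteq D_H$, and $\pi \circ s$ is the identity on $B_s$.
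\end{enumerate}
\end{dfn}

Padding with $1$ shows that (P2) also holds for shorter products.

\begin{prop}\label{quotient}
If $P$ is an $n$-picture whose group is finitely generated and virtually free, then its data induce an $n$-picture on some finite quotient of $P$.
\end{prop}

\begin{proof}
For $h \in H \in \Hh$, put $D_H(h) = \{x \in D_H \mid \pi(x) = h\}$. This set is either empty or a coset of a subgroup of finite index in $D_H$, and such a subgroup is finitely generated. By (P2), each of the finitely many sets
$$D_{H_1}(h_1) \cdots D_{H_n}(h_n) \quad \textrm{with } h_1 \cdots h_n \neq 1$$
omits $1$. By Theorem \ref{rz}, there is one finite quotient in which all of their images omit $1$. Since $n \geq 2$, two elements of $\bigcup_H D_H$ with the same image have the same value under $\pi$. So $\pi$ passes to the quotient, and (P1)--(P3) hold there.
\end{proof}

\begin{prop}\label{partite}
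Let $P$ be a finite $2n$-picture, where $n \geq 2$, and let $1 \leq j \leq m$. For every $r$ there is a finite $n$-picture $P'$, with set of homomorphisms $\Ss'$, that has the following property. For every $r$-coloring $\chi$ of the subgroups of $P'$ there is a homomorphism $\iota: P \raw P'$ such that
\begin{enumerate}
\item $\iota \circ s \in \Ss'$ for all $s \in \Ss$, and
\item $\chi(\iota(s(A_j)))$ is the same for all $s \in \Ss$ with $A_j \subseteq B_s$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $D = D_{A_j}$ and $\Sigma = \{s \in \Ss \mid A_j \subseteq B_s\}$. Take $N$ from Theorem \ref{hj} for $\Sigma$ and $r$, and let
$$C = \{(x_1, \ldots, x_N) \in D^N \mid \pi(x_1) = \cdots = \pi(x_N)\}.$$
The common value defines a homomorphism $\pi: C \raw A_j$. A line $\ell$ of length $N$ over $\Sigma$ defines an injective homomorphism $\ell: D \raw C$ by
$$\ell(x)_k = \begin{cases} x & \textrm{if } \ell_k = *,\\ s(\pi(x)) & \textrm{if } \ell_k = s \in \Sigma. \end{cases}$$
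It satisfies $\pi \circ \ell = \pi$. For each line, take a copy $P_\ell$ of $P$ with an isomorphism $\iota_\ell: P \raw P_\ell$. Let $Q$ be the free product of $C$ and the $P_\ell$, amalgamated by $\iota_\ell(x) = \ell(x)$ for $x \in D$.

For $H \in \Hh$, let $C_H = C \cap (D \cap D_H)^N$. Let $Q_H \leq Q$ be generated by $C_H$ and all the $\iota_\ell(D_H)$. If $x \in D \cap D_H$, then $\pi(x) \in A_j \cap H$, so (P3) gives $s(\pi(x)) \in D \cap D_H$ for all $s \in \Sigma$. It follows that
$$C_H \cap \ell(D) = \ell(D \cap D_H) = \iota_\ell(D_H) \cap \ell(D).$$
By Proposition \ref{amalgam}(3),
\begin{equation}\label{meet}
Q_H \cap P_\ell = \iota_\ell(D_H).
\end{equation}

An \emph{$H$-letter} is either an element $c \in C_H$, with \emph{value} $\pi(c)$, or an expression $\iota_\ell(x)$ with $x \in D_H$, with value $\pi(x)$. These values lie in $H$. The value of a word is the product of the values of its letters.

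\smallskip
\emph{Claim.} Let $w_k$ be a word in $H_k$-letters, for $1 \leq k \leq n$. If $w_1 \cdots w_n = 1$ in $Q$, then this word has value $1$.

\smallskip
Put $Y_k = w_1 \cdots w_{k-1}Q_{H_k}$. It suffices to find $\varphi: Q \raw \Delta$ such that
\begin{align}
\varphi(qc) &= \varphi(q)\pi(c) && \textrm{for all } q \in Q \textrm{ and } c \in C, \label{phi1}\\
\varphi(q\iota_\ell(x)) &= \varphi(q)\pi(x) && \textrm{for all } k, \ell, \textrm{ all } q \in Y_k \textrm{ and all } x \in D_{H_k}. \label{phi2}
\end{align}
Indeed, reading the word letter by letter then shows that $\varphi(1)$ equals $\varphi(1)$ times its value.

We first work in a single coset of some $P_\ell$, which we identify with $P$ by a left translation and $\iota_\ell$. By \eqref{meet}, each $Y_k$ meets it in at most one coset of $D_{H_k}$. For $q \in P$ and $x \in D$, draw an edge of kind $0$ from $q$ to $qx$. For $q \in P \cap Y_k$ and $x \in D_{H_k}$, draw an edge of kind $k$ from $q$ to $qx$. In both cases give the edge the value $\pi(x)$.

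Suppose that some closed walk has value different from $1$, and take a shortest one. By (P1), it has no two cyclically consecutive edges of kind $0$, as these could be merged. Nor does it have two edges of the same kind $k \geq 1$. For suppose that it contains a segment $e, u, e'$, where $e$ and $e'$ have kind $k$. The ends of the walk $u$ lie in the same coset of $D_{H_k}$, so they are joined by an edge of kind $k$. By minimality, this edge has the same value as $u$. Then (P1) lets us replace the whole segment by one edge of the same value. Hence the walk has length at most $2n$, which contradicts (P2) for $P$.

So all closed walks have value $1$. It follows that there is a function $\psi$ from this coset of $P_\ell$ to $\Delta$ that satisfies \eqref{phi2}, and satisfies \eqref{phi1} for $c \in \ell(D)$. The same is true of $\delta\psi$, for any $\delta \in \Delta$.

We now define $\varphi$ on the cosets of $C$, moving outward in the tree of Proposition \ref{amalgam}(2). At the root $C$, put $\varphi = \pi$. Suppose that we reach a coset of $P_\ell$ from a coset of $C$ on which $\varphi$ is defined. The two meet in one coset of $\ell(D)$, so some $\delta\psi$ agrees with $\varphi$ on their intersection. Every other neighboring coset of $C$ also meets this coset of $P_\ell$ in one coset of $\ell(D)$. Put $\varphi = \delta\psi$ there, and extend $\varphi$ to that neighbor by \eqref{phi1}. Because the graph is a tree, each coset of $C$ is treated exactly once. The resulting $\varphi$ satisfies \eqref{phi1} and \eqref{phi2}, and the Claim is proved.

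\smallskip
By the Claim, assigning to an element of $Q_H$ the value of any word in $H$-letters representing it gives a well-defined map $\pi: \bigcup_H Q_H \raw \Delta$. This map satisfies (P1) and (P2), and the homomorphisms $\iota_\ell \circ s$, for all lines $\ell$ and all $s \in \Ss$, satisfy (P3). So $Q$ is an $n$-picture. By Propositions \ref{amalgam}(1) and \ref{quotient}, there is a quotient map $\theta: Q \raw P'$ onto a finite $n$-picture.

Given $\chi$, color the word $(s_1, \ldots, s_N) \in \Sigma^N$ by the color of the subgroup
$$\theta(\{(s_1(a), \ldots, s_N(a)) \mid a \in A_j\}).$$
Choose a line $\ell$ whose points have one color. The subgroup associated with the point obtained by substituting $s \in \Sigma$ is $\theta(\ell(s(A_j))) = \theta(\iota_\ell(s(A_j)))$. So $\iota = \theta \circ \iota_\ell$ is as required.
\end{proof}

\begin{thm}\label{finite}
Suppose that some ordered group contains a finite family of copies of $B$ that is $r$-Ramsey for $A$. Then some finite ordered group $C$ satisfies $C \raw (B)^A_r$.
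\end{thm}

\begin{proof}
Let $\Delta$ be the group and $\B$ the family. The free product of the members of $\B$ has a natural homomorphism to $\Delta$. Let $D_H$ be generated by the subgroups $B' \cap H$ of the free factors $B' \in \B$, let $\pi$ be the restriction of the natural homomorphism, and let $\Ss$ consist of the inclusions of the factors. This is an $n$-picture for every $n$. By Proposition \ref{quotient}, there is a finite $2^{m+1}$-picture $P_0$. For $j = 1, \ldots, m$, apply Proposition \ref{partite} to $P_{j-1}$ and $j$, obtaining a finite $2^{m+1-j}$-picture $P_j$.

Let $C = P_m$. Order it so that $1$ is least, and so that $x < y$ whenever $\pi(x)$ and $\pi(y)$ are defined and $\pi(x) < \pi(y)$. By (P3), each homomorphism of this picture is an embedding of ordered groups.

Let $\chi$ be an $r$-coloring of the copies of $A$ in $C$, extended arbitrarily to all subgroups. For $j = m, \ldots, 1$ in turn, take $\iota_j: P_{j-1} \raw P_j$ from Proposition \ref{partite} for the coloring $K \mapsto \chi(\iota_m \cdots \iota_{j+1}(K))$, and let $c_j$ be the color in (2). For $B' \in \B$, take a homomorphism $s$ of the picture $P_0$ with domain $B'$, and put $s_{B'} = \iota_m \circ \cdots \circ \iota_1 \circ s$. This is a homomorphism of the picture $P_m$, and
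$$\chi(s_{B'}(A_j)) = c_j \quad \textrm{whenever } A_j \subseteq B'.$$
Since $\B$ is $r$-Ramsey for $A$, some $B'$ is homogeneous for the coloring $A_j \mapsto c_j$. Then $s_{B'}(B')$ is a copy of $B$ that is homogeneous for $\chi$.
\end{proof}

\begin{thm}\label{main}
The class of all finite ordered groups has RP. Equivalently, for all finite ordered groups $A, B$ and every $r$ there is $n$ such that
$$(\Sym(n), <_{\mathrm{lex}}) \raw (B)^A_r .$$
\end{thm}

\begin{proof}
If $A$ does not embed in $B$, then $B$ is a witness. Otherwise, combine Theorems \ref{seed} and \ref{finite}. The second form follows because every finite ordered group embeds in a lexicographically ordered symmetric group.
\end{proof}

\section{applications}

Finite ordered groups have the joint embedding property, by taking direct products. So they form a \fr\ class, by Theorem \ref{main}. Every order on a subgroup of a finite group extends to the whole group, so the limit is an expansion $(\U,<)$ of Hall's group.

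\begin{cor}
The group $\Aut(\U,<)$ is extremely amenable, and $(\U,<)$-indexed indiscernible sequences have the modeling property.
\end{cor}

\begin{proof}
For a locally finite ordered \fr\ limit, each of these statements is equivalent to RP for its age, by \cite{kpt05} and \cite[Theorem 2.10]{sc21} respectively.
\end{proof}

An arbitrary order carries more information than RP requires. We now find the optimal expansion. It resembles the admissible orderings of \cite{ehn21}.

\begin{dfn}\label{frame}
A \textbf{frame} on a locally finite group consists of:
\begin{enumerate}[label=(\roman*)]
\item a set $R$ consisting of $1$ and one generator of each nontrivial cyclic subgroup of prime power order, such that $x^p \in R$ for every $p$-element $x \in R$;
\item for each prime $p$ and each $p$-element $w \in R$, including $w=1$, a linear order $\prec$ on $\{x \in R \setminus \{1\} \mid x^p = w\}$.
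\end{enumerate}
Distinct elements of one of the sets in (ii) are \emph{siblings}.
\end{dfn}

We view a frame as an expansion by one unary and one binary relation. It restricts to a frame on every subgroup.

\begin{obs}\label{count}
A frame on a finite group $A$ can be built by choosing generators in order of increasing size of the subgroup. There are $p-1$ choices for a subgroup of order $p$, and $p$ choices for each larger cyclic $p$-subgroup. For a cyclic $p$-subgroup $K$, possibly trivial, let $c_p(K)$ be the number of cyclic subgroups of $A$ that contain $K$ with index $p$. Then the number of frames on $A$ is
$$t(A) = \prod_{p \textrm{ prime}} \Bigl( c_p(1)!\,(p-1)^{c_p(1)} \prod_{K \neq 1} c_p(K)!\, p^{c_p(K)} \Bigr),$$
where the inner product is over the nontrivial cyclic $p$-subgroups of $A$.

In the same way, frames on several subgroups of $A$ extend to a frame on $A$, provided that they agree on pairwise intersections and the union of their relations $\prec$ has no cycle. In particular, finite framed groups have the joint embedding property.
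\end{obs}

The next proof is a semi-retraction argument in the sense of \cite{sc21}, carried out on finite structures.

\begin{prop}\label{frameRP}
Finite framed groups are rigid, and their class has RP.
\end{prop}

\begin{proof}
An order determines a frame. For a nontrivial cyclic $p$-subgroup, choose recursively the least generator whose $p$th power has been chosen, and let $\prec$ be the restriction of the order to siblings.

Conversely, a frame determines an order. For distinct $x, z \in R$ of the same $p$-power order, take the largest $i$ with $x^{p^i} \neq z^{p^i}$. These two powers are siblings, and we compare $x$ and $z$ as they compare. Each nontrivial $p$-element, of order $q$ say, is uniquely of the form $x^k$, where $x \in R$ has order $q$ and $1 \leq k < q$. Order these elements lexicographically by $(q,k,x)$, with the identity before them. Finally, compare arbitrary elements by their $p$-parts, at the least prime $p$ where these differ.

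Both constructions turn embeddings into embeddings. Passing from a frame to an order and back returns the original frame. Rigidity follows. Given finite framed groups $A$ and $B$, order them in this way, take $C \raw (B)^A_r$ from Theorem \ref{main}, and give $C$ the frame determined by its order. Ordered copies of $A$ and $B$ in $C$ are then framed copies, and every framed copy of $A$ in $B$ is an ordered copy. So $C \raw (B)^A_r$ as framed groups.
\end{proof}

Thus finite framed groups also have the amalgamation property.

\begin{prop}\label{expansion}
For every finite group $A$ there is a finite group $B$ such that, whatever frames are put on $A$ and $B$, the first embeds in the second.
\end{prop}

\begin{proof}
A \emph{twist} is specified by an integer $u_p$ prime to $p$ for each prime $p$, and a set of prime powers. It changes a frame by replacing each $p$-element $x \in R$ with $x^{u_p}$, transporting $\prec$, and then reversing $\prec$ on the elements whose order is in the given set. A twist commutes with embeddings and permutes the frames on $A$. Let $A'$ be a finite framed group that contains all framed versions of $A$. Then every twist of $A'$ also contains all of them.

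For each prime power $q = p^j > 1$, let
$$K_q = \gen{a,b \mid ab = ba,\ a^p = b^p,\ a^q = 1},$$
and fix a frame on $K_q$ with $a, b \in R$ and $a \prec b$. Let $x \prec z$ be siblings of order $q$ in $A'$. The element $x^p = z^p$ is central in $L = \gen{x,z}$. Form the central product $L'$ of $L$ with a cyclic group $\gen{y}$ of order $q$, identifying $y^p$ with $x^p$. Transport the frame of $K_q$ to $\gen{x,y}$ by $(a,b) \mapsto (x,y)$, and to $\gen{y,z}$ by $(a,b) \mapsto (y,z)$.

The pairwise intersections of $L$, $\gen{x,y}$ and $\gen{y,z}$ are $\gen{x}$, $\gen{y}$ and $\gen{z}$, and the three frames agree on these. Among the chosen $p$th roots of $x^p$, the three orders share only the points $x,y,z$, with $x \prec y$, $y \prec z$ and $x \prec z$. Any other set of siblings has at most one shared point. So the union of the orders has no cycle, and the frames extend to $L'$ by Observation \ref{count}. Amalgamate $L'$ with $A'$ over $L$, for each pair of siblings in turn, to obtain a finite framed group $A'' \supseteq A'$.

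By Proposition \ref{frameRP}, there is a finite framed group $B$ with the following property. For every second frame $\Phi$ on $B$, there is a copy of $A''$ in which every isomorphism between framed subgroups also preserves $\Phi$. To get this, color each copy of each framed subgroup of $A''$ by the pullback of $\Phi$ to that subgroup. Fix $\Phi$, and identify $A''$ with such a copy.

If $x, z \in R$ have the same order, then $x \mapsto z$ defines an isomorphism of the framed groups $\gen{x}$ and $\gen{z}$. For each prime $p$, take $x \in R \cap A''$ of largest $p$-power order, and let $x^{u_p}$ be the generator of $\gen{x}$ chosen by $\Phi$, with $u_p$ prime to $p$. By Definition \ref{frame}(i), $\Phi$ then chooses $z^{u_p}$ for every $p$-element $z \in R \cap A''$.

Moreover, $\Phi$ orders the pair $(a^{u_p}, b^{u_p})$ in the same way in all framed copies of $K_q$ in $A''$. For siblings $x \prec z$ of order $q$ in $A'$, it therefore orders $(x^{u_p}, y^{u_p})$ and $(y^{u_p}, z^{u_p})$ in that way, where $y$ is as above. By transitivity, the same holds for $(x^{u_p}, z^{u_p})$. So $\Phi$ restricts to a twist of the frame of $A'$, and hence it contains every framed version of $A$.
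\end{proof}

The \emph{Ramsey degree} of a finite group $A$ is the least $d$ with the following property. For every finite group $B$ and every $r$ there is a finite group $C$ such that every $r$-coloring of the subgroups of $C$ isomorphic to $A$ takes at most $d$ values inside some subgroup isomorphic to $B$.

\begin{thm}\label{degrees}
\leavevmode
\begin{enumerate}
\item The Ramsey degree of a finite group $A$ is $t(A)/|\Aut(A)|$.
\item The universal minimal flow of $\Aut(\U)$ is the compact metrizable space of all frames on $\U$.
\end{enumerate}
\end{thm}

\begin{proof}
By rigidity, $\Aut(A)$ acts freely on the frames on $A$. So there are $d = t(A)/|\Aut(A)|$ framed versions of $A$ up to isomorphism. Framing $B$ and applying Proposition \ref{frameRP} to each version shows that the degree is at most $d$. For the lower bound, take $B$ from Proposition \ref{expansion}. Given any $C$, frame it, and color each subgroup isomorphic to $A$ by its framed isomorphism type. All $d$ colors occur in every subgroup isomorphic to $B$.

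For (2), frames extend from subgroups, so the \fr\ limit of the finite framed groups is a precompact relational expansion of $\U$. By \cite[Theorem 5]{nvt13}, if the age of such an expansion consists of rigid structures and has RP and the expansion property, then the orbit closure of the expansion is the universal minimal flow. These hypotheses are Propositions \ref{frameRP} and \ref{expansion}. The orbit closure consists of the expansions of $\U$ whose restriction to each finite subgroup is a frame, that is, of all frames on $\U$.
\end{proof}

For example, cyclic groups and the Klein four-group have Ramsey degree $1$. The group $\Sym(3)$ and the quaternion group have degree $2$, and $(\mathbb{Z}/2\mathbb{Z})^3$ has degree $30$. The cyclic case can be stated without reference to orders or frames.

\begin{cor}
For every finite group $B$ and every $r$ there is $n$ with the following property. For every $r$-coloring of the cyclic subgroups of $\Sym(n)$, there is a subgroup isomorphic to $B$ in which the color of a cyclic subgroup depends only on its order.
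\end{cor}

\begin{proof}
Apply Theorem \ref{degrees}(1) once for each order of an element of $B$, and embed the resulting group in a symmetric group.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bhjn26} S.~Brenner, J.~Hubi\v{c}ka, C.~Jahel and J.~Ne\v{s}et\v{r}il. Parity obstructions to precompact Ramsey expansions. arXiv:2611.38698, 2026.

\bibitem{ehn21} D.~M. Evans, J.~Hubi\v{c}ka and J.~Ne\v{s}et\v{r}il. Ramsey properties and extending partial automorphisms for classes of finite structures. \emph{Fund. Math.}, 253:121--153, 2021.

\bibitem{gi14} R.~H. Gilman. Generalized small cancellation presentations for automatic groups. \emph{Groups Complex. Cryptol.}, 6:93--101, 2014.

\bibitem{glr72} R.~L. Graham, K.~Leeb and B.~L. Rothschild. Ramsey's theorem for a class of categories. \emph{Adv. Math.}, 8:417--433, 1972.

\bibitem{hj63} A.~W. Hales and R.~I. Jewett. Regularity and positional games. \emph{Trans. Amer. Math. Soc.}, 106:222--229, 1963.

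\bibitem{ha59} P.~Hall. Some constructions for locally finite groups. \emph{J. London Math. Soc.}, 34:305--319, 1959.

\bibitem{hl00} B.~Herwig and D.~Lascar. Extending partial automorphisms and the profinite topology on free groups. \emph{Trans. Amer. Math. Soc.}, 352:1985--2021, 2000.

\bibitem{hk25} J.~Hubi\v{c}ka and M.~Kone\v{c}n\'{y}. Twenty years of Ne\v{s}et\v{r}il's classification programme of Ramsey classes. arXiv:2501.17293, 2025.

\bibitem{hkn22} J.~Hubi\v{c}ka, M.~Kone\v{c}n\'{y} and J.~Ne\v{s}et\v{r}il. All those EPPA classes (strengthenings of the Herwig--Lascar theorem). \emph{Trans. Amer. Math. Soc.}, 375:7601--7667, 2022.

\bibitem{hn19} J.~Hubi\v{c}ka and J.~Ne\v{s}et\v{r}il. All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms). \emph{Adv. Math.}, 356:106791, 2019.

\bibitem{js06} T.~Januszkiewicz and J.~\'{S}wi\k{a}tkowski. Simplicial nonpositive curvature. \emph{Publ. Math. Inst. Hautes \'{E}tudes Sci.}, 104:1--85, 2006.

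\bibitem{kpt05} A.~S. Kechris, V.~G. Pestov and S.~Todor\v{c}evi\'{c}. \fr\ limits, Ramsey theory, and topological dynamics of automorphism groups. \emph{Geom. Funct. Anal.}, 15:106--189, 2005.

\bibitem{ne05} J.~Ne\v{s}et\v{r}il. Ramsey classes and homogeneous structures. \emph{Combin. Probab. Comput.}, 14:171--189, 2005.

\bibitem{nr78} J.~Ne\v{s}et\v{r}il and V.~R\"{o}dl. On a probabilistic graph-theoretical method. \emph{Proc. Amer. Math. Soc.}, 72:417--421, 1978.

\bibitem{nr89} J.~Ne\v{s}et\v{r}il and V.~R\"{o}dl. The partite construction and Ramsey set systems. \emph{Discrete Math.}, 75:327--334, 1989.

\bibitem{nvt13} L.~Nguyen Van Th\'{e}. More on the Kechris--Pestov--Todorcevic correspondence: precompact expansions. \emph{Fund. Math.}, 222:19--47, 2013.

\bibitem{ot12} M.~Otto. Highly acyclic groups, hypergraph covers, and the guarded fragment. \emph{J. ACM}, 59(1), Article 5, 2012.

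\bibitem{rr23} C.~Reiher and V.~R\"{o}dl. The girth Ramsey theorem. arXiv:2308.15589, 2023.

\bibitem{rz93} L.~Ribes and P.~A. Zalesskii. On the profinite topology on a free group. \emph{Bull. London Math. Soc.}, 25:37--43, 1993.

\bibitem{sc21} L.~Scow. Ramsey transfer to semi-retractions. \emph{Ann. Pure Appl. Logic}, 172:102891, 2021.

\bibitem{se80} J.-P. Serre. \emph{Trees}. Springer, 1980.

\bibitem{vo80} B.~Voigt. The partition problem for finite abelian groups. \emph{J. Combin. Theory Ser. A}, 28:257--271, 1980.

\end{thebibliography}

\end{document}
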